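\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}

\begin{document}
\title{\textsc{On the invariant cycles theorem and the Tate conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textsc{Abstract -} \begin{small}
We study the invariant cycles sequence of a semistable variety of any dimension over a $p$-adic field. We assume the Tate conjecture over finite fields for one prime, without semisimplicity and without the standard conjectures. We show that the only possible obstruction to exactness, and to the $\ell$-adic and $p$-adic weight-monodromy conjectures, is then a single motive of rank three over $\Fp$, the same for all varieties. The obstruction vanishes if this motive lifts to characteristic zero. If the Tate conjecture holds for all primes, the same lifting property implies that Frobenius is semisimple.
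\end{small}

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\mathcal V$ and residue field $k$. A projective strictly semistable $\mathcal V$-scheme $X$ has an invariant cycles sequence
\begin{equation}\label{IC}
H^i_{\rm rig}(X_k)\otimes K\longrightarrow H^i_{\rm dR}(X_K)\stackrel{N}{\longrightarrow}H^i_{\rm dR}(X_K).
\end{equation}
Its exactness says that $D_{\rm crys}(H^i(X_{\overline K},\Q_p))$ is the image of the rigid cohomology of the special fiber. For curves this has a combinatorial proof, and it may fail with unipotent coefficients \cite{CCDI}. In general it follows from the $p$-adic weight-monodromy conjecture \cite{Ch}.

The weight-monodromy conjecture is known in dimension at most two. In higher dimension its $\ell$-adic form is known for $p$-adically uniformized varieties \cite{It}, for complete intersections in toric and abelian varieties \cite{Sc,We} (see \cite{BKV} for the $p$-adic toric case), for hyper-K\"ahler varieties \cite{IZ}, and when the log special fiber lifts \cite{Na2}. By the argument of \cite{MS,GN}, the general case would follow from the standard conjectures of Lefschetz and Hodge type.

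Here we ask what can be deduced from the algebraicity of Tate classes. For a prime $v$, let $H_v$ be $v$-adic cohomology if $v\neq p$ and crystalline cohomology if $v=p$. Let $F$ be the Frobenius. Consider the statement

\medskip\noindent
$(T_v)$ \emph{For every smooth projective $\Fp$-scheme $Y$ and every $r$, the cycle classes span $H^{2r}_v(Y)(r)^{F=1}$.}
\medskip

\noindent
It is not known to imply that $F$ is semisimple, or that numerical and homological equivalence agree. Suppose that $(T_\ell)$ holds and that $F$ is not semisimple on some $H_\ell(Y)$. We will see that there is then a unique motive $A$ of rank three over $\Fp$, with rational coefficients, such that $F$ acts on $H_\ell(A)$ by one unipotent Jordan block. It carries a non-degenerate symmetric form, unique up to similitude.

\begin{teo}\label{main}
Assume $(T_\ell)$ for one prime $\ell$, possibly equal to $p$. Suppose that one of the following holds:
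\begin{itemize}
\item[(a)] the motive $A$ does not exist;
\item[(b)] the ternary quadratic space $H_v(A)$ is anisotropic for some prime $v$;
\item[(c)] the motive $A$ lifts to characteristic zero (Definition \ref{lift}).
\end{itemize}
Then the weight-monodromy conjecture holds for all smooth proper varieties over all finite extensions of $\Q_p$, and for all primes, including $p$. In particular (\ref{IC}) is exact for all $X$ and $i$.
\end{teo}

Condition (b) is what Hilbert reciprocity would give if the spaces $H_v(A)$ came from one definite form over $\Q$.

In characteristic zero the Tate conjecture implies semisimplicity, by a theorem of Moonen \cite{Moo}. Our method gives the following counterpart.

\begin{teo}\label{ss}
Assume $(T_v)$ for all primes $v$. Then $F$ is semisimple on every $H_v(Y)$ if and only if every motive of rank three over $\Fp$ with unipotent Frobenius lifts to characteristic zero. In this case the standard conjectures hold over $\overline{\mathbb F}_p$.
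\end{teo}

Both theorems are conditional. We do not prove the weight-monodromy conjecture, and we have not been able to show that (b) is automatic. A proof of the Tate conjecture has been announced in \cite{Su}; we make no use of it.

Several ideas are borrowed. Choosing a prime at which homological and numerical equivalence agree goes back to Clozel \cite{Cl}. The appearance of $SL_2$ from a unipotent operator, and the link between numerically trivial cycles and unstable vectors, come from Andr\'e--Kahn and O'Sullivan \cite{AK,OS}. Comparing the real and $p$-adic invariants of a motive is Ancona's method \cite{An,AM}.

The article is organized as follows. In \S2 we fix the category of motives. In \S3 we prove the Hodge index inequality that we need. In \S4 we show that the equality of homological and numerical equivalence at one prime gives the weight-monodromy conjecture at every prime. In \S5 we construct $A$, and in \S6 we prove that (c) implies (b) and conclude. The appendix relates $A$ to the unipotent coefficients of \cite{CCDI}.

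\section{Notation and Settings. Motives over $\Fp$}

A smooth projective variety over a finite field of characteristic $p$ will be regarded as an $\Fp$-scheme. Thus each $H_v$ has coefficients in $\Q_v$, and $F$ acts linearly.

Let $\M$ be the category of motives over $\Fp$ with rational coefficients, where a cycle is declared zero if its class vanishes in every $H_v$. We define $\M(k)$ in the same way over a finite field $k$. By \cite{KM} the K\"unneth projectors are polynomials in $F$ which do not depend on $v$. We use them to change the commutativity constraint in the usual way. Then the $H_v$ are tensor functors to vector spaces. The characteristic polynomial of an endomorphism in $\M$ is rational and independent of $v$.

A morphism $u:M\to M'$ is numerically trivial if $\mathrm{Tr}(u'u)=0$ for all $u':M'\to M$. These morphisms form a tensor ideal. The quotient $\overline{\M}$ is semisimple, with finite dimensional spaces of morphisms $\overline{\Hom}$ \cite{Ja}.

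The numerically trivial endomorphisms of $M$ act on each $H_v(M)$ as an algebra of nilpotent matrices. So any product of $\mathrm{rank}(M)$ of them is zero. It follows that idempotents lift from $\overline{\M}$ to $\M$, and that a morphism is invertible if it is invertible in $\overline{\M}$. We call $M$ \emph{simple} if it is simple in $\overline{\M}$. Every motive is a direct sum of simple ones.

\begin{lemma}\label{tate}
Assume $(T_\ell)$.
\begin{itemize}
\item[(i)] $\overline{\Hom}(M,M')\otimes\Q_\ell$ is the quotient of $\Hom_F(H_\ell M,H_\ell M')$ by the kernel of its trace pairing with $\Hom_F(H_\ell M',H_\ell M)$.
\item[(ii)] If $Y$ has pure dimension $d$ and $L$ is ample, then $L^i:h^{d-i}(Y)\to h^{d+i}(Y)(i)$ is invertible in $\M$.
\end{itemize}
\end{lemma}
\begin{proof}
By $(T_\ell)$ the map $\Hom(M,M')\otimes\Q_\ell\to\Hom_F(H_\ell M,H_\ell M')$ is onto, and likewise with $M$ and $M'$ exchanged. The kernel of a rational pairing commutes with extension of scalars, which gives (i). The inverse of $H_\ell(L^i)$ commutes with $F$. By (i), $L^i$ is invertible in $\overline{\M}\otimes\Q_\ell$, hence in $\overline{\M}$, hence in $\M$.
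\end{proof}

When (ii) holds, the Lefschetz decomposition is given by correspondences \cite{Kl}. The same is then true in $\M(k)$, since $Y\times_kY$ is open and closed in $Y\times_{\Fp}Y$.

\section{A Hodge index inequality}

This section is unconditional. Varieties are over $\overline{\mathbb F}_p$, cohomology is $v$-adic for some $v\ne p$, and we omit Tate twists.

\begin{teo}\label{index}
Let $Y$ be smooth and projective of pure dimension $d$, and let $L$ be ample. Let $\alpha\in H^{2c}(Y)$ be a rational combination of cycle classes, with $2c\le d$ and $L^{d-2c+1}\alpha=0$. Then
$$(-1)^c\int_YL^{d-2c}\alpha^2\ge0.$$
\end{teo}

For abelian varieties the strict inequality is now known; see \cite{Mi}. We will support $\alpha$ on a singular ample divisor, as in \cite{Th}, and then pass to high powers of $Y$. The first lemma belongs to the description of the perverse filtration in \cite{dCM}.

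\begin{lemma}\label{perv}
Let $f:Z\to T$ be a morphism of projective varieties of dimension $n$, with $Z$ smooth. Let $\eta$ be the pullback of an ample rational class. If $u\in H^{n-1}(Z)$ and $\eta u=0$, then $\int_Zu\,f^*y=0$ for all $y\in H^{n+1}(T)$.
\end{lemma}
\begin{proof}
By \cite[6.2.5, 6.2.10]{BBD} we have $Rf_*\Q_v[n]=\bigoplus P_i[-i]$, with $P_i$ perverse and satisfying hard Lefschetz. The component of $u$ in $H^{-1-i}(T,P_i)$ is killed by $\eta$, so it vanishes for $i\ge0$. The integral factors through the trace map $Rf_*\Q_v[n]\to\omega_T[-n]$. The target lies in ${}^pD^{\ge0}$, so this map is zero on $P_i[-i]$ for $i<0$.
\end{proof}

\begin{lemma}\label{key}
Let $Y$ be smooth, projective and connected of dimension $d$. Let $g_i:D_i\to Y$ be finitely many morphisms from smooth projective connected varieties of dimension $d-1$, generically finite onto their images. Put $D=\sum g_{i*}[D_i]$, and suppose that $L$ and $L-D$ are ample. Let $\beta_i\in H^{d-2}(D_i)$ and $\alpha=\sum g_{i*}\beta_i$. If
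$$L\alpha=0\qquad\text{and}\qquad g_i^*\alpha=\lambda L\beta_i\ \text{ for all }i$$
with a rational number $\lambda>1$, then $\alpha=0$.
\end{lemma}
\begin{proof}
We denote the pullbacks of $L$ and $\alpha$ by the same letters. By \cite{dJ} there is an alteration $\pi:Y'\to Y$, with $Y'$ smooth and projective, such that $\pi^*D=\sum a_CC$ has smooth components $C$.

We first move the $\beta_i$ to these components. The refined pullback of $[D_i]$ along $\pi$ is a cycle $\Gamma_i$ of dimension $d-1$ on $D_i\times_YY'$, which induces $\pi^*g_{i*}$. Write $\Gamma_i=\sum_C\Gamma_{i,C}$, with $\Gamma_{i,C}$ supported on $D_i\times_YC$. Each $\Gamma_{i,C}$ gives an $H^*(Y)$-linear map $H^*(D_i)\to H^*(C)$ of degree zero. Refined pullback commutes with proper pushforward, so $\sum_i\Gamma_{i,C}(1)=a_C$. Put $\beta_C=a_C^{-1}\sum_i\Gamma_{i,C}(\beta_i)$. List the components with their multiplicities as $\iota_j:C_j\to Y'$, $1\le j\le m$. Then
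\begin{equation}\label{moved}
\sum_j\iota_{j*}\beta_{C_j}=\alpha,\qquad \iota_j^*\alpha=\lambda L\beta_{C_j}.
\end{equation}

Start from $Z_0=Y'\times\mathbb P^1$ and $S_0=Y'\times\{0\}$. Let $Z_j$ be the blow-up of $Z_{j-1}$ along $C_j\subset S_{j-1}\cong Y'$, and let $S_j\cong Y'$ be the strict transform of $S_{j-1}$. Put $Z=Z_m$ and $S=S_m$. Let $E_j$ be the pullback to $Z$ of the $j$-th exceptional divisor, and let $H$ be the class of $Y'\times\{\infty\}$. Then $H=S+\sum E_j$.

Pull $\beta_{C_j}$ back to the $j$-th exceptional divisor, push it into $Z_j$, and pull it back to $Z$. Let $w\in H^d(Z)$ be the sum of these classes. The $j$-th exceptional divisor meets $S_j$ transversally along $C_j$. So (\ref{moved}) gives
$$Sw=S\alpha,\qquad Hw=0,\qquad \lambda Lw=(H-S)\alpha.$$
Now set
$$b=\frac1{\lambda-1},\qquad \eta=L+S+bH,\qquad u=\lambda w-(\lambda-1)\alpha.$$
We have $Lu=(H-S)\alpha$, $Su=S\alpha$ and $bHu=-H\alpha$. Hence $\eta u=0$.

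Let $T$ be the blow-up of $Y\times\mathbb P^1$ along $D\times\{0\}$. The ideal of this subscheme becomes $\mathcal O(-\sum E_j)$ on $Z$. Indeed, on $Z_0$ it is locally $(t,f_1\cdots f_m)$, where $f_j$ is an equation of $C_j$. In the two charts of the first blow-up it becomes $(t)$ and $f_1\cdot(t/f_1,f_2\cdots f_m)$, and we continue by induction. So there is a morphism $f:Z\to T$.

Moreover $T$ is closed in $\mathbb P(\mathcal O(-D)\oplus\mathcal O(-H))$, and $\eta$ is the pullback of $\mathcal O(1)+L+(1+b)H$. This class is ample, because $L-D+(1+b)H$ and $L+bH$ are ample on $Y\times\mathbb P^1$. Lemma \ref{perv} gives, for every $y\in H^d(Y)$,
$$0=\int_ZuHy=-(\lambda-1)\deg(\pi)\int_Y\alpha y.$$
Therefore $\alpha=0$.
\end{proof}

\begin{lemma}\label{power}
Let $d$ be even and let $g:D_1\to Y$ be as in Lemma \ref{key}. Suppose that the class $L$ of $g_*[D_1]$ is ample. If $\alpha=g_*\beta\in H^d(Y)$, $L\alpha=0$ and $g^*\alpha=\lambda L\beta$ with $\lambda>0$ rational, then $\alpha=0$.
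\end{lemma}
\begin{proof}
On $Y^n$ take the ample class $2(L_1+\dots+L_n)$ and the $n$ maps $Y^{i-1}\times D_1\times Y^{n-i}\to Y^n$, with the classes
$$\beta_i=\tfrac1n\,\alpha^{\otimes(i-1)}\otimes\beta\otimes\alpha^{\otimes(n-i)}.$$
Their pushforwards add up to $\alpha^{\otimes n}$. Since $L\alpha=0$, the equations of Lemma \ref{key} hold with $n\lambda/2$ in place of $\lambda$. For $n>2/\lambda$ we get $\alpha^{\otimes n}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
We use induction on $d$, and we may take $Y$ connected. If $2c<d$, the restriction of $\alpha$ to a smooth hyperplane section is primitive by weak Lefschetz, and we are done. So let $d=2c$. The cases $c\le1$ are classical. Assume $c\ge2$ and $\alpha^2\ne0$. Then $R=\Q[L]\oplus\Q\alpha$ is a subalgebra of $H^*(Y)$ which satisfies Poincar\'e duality.

There is $x\in K_0(Y)$ with $\mathrm{ch}(x)=a\alpha$ for some integer $a>0$. Modulo the classes of powers of $L$, it is the class of a vector bundle, because every vector bundle is a subbundle of a sum of such powers. After twisting we obtain a very ample bundle $E$, of rank $r$, with $\mathrm{ch}(E)\in a\alpha+\Q[L]$. We rescale $L$ so that $c_1(E)=L$.

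Let $\xi$ be the tautological class on $\mathbb P(E)$. Let $D_1\subset\mathbb P(E)$ be cut out by $r$ general sections of $E$. It is smooth and connected of dimension $d-1$, and the projection $g:D_1\to Y$ satisfies $g_*[D_1]=L$. The fibers of $g$ are the projective spaces of the cokernels of $\mathcal O^r\to E$. The locus of corank at least $j$ has codimension at least $j^2$, so $g$ is semismall. By \cite{BBD}, hard Lefschetz holds for $L$ on $H^*(D_1)$.

Let $R'$ be the image of $R[\xi]$ in $H^*(D_1)$, graded by codimension. A class $x$ on $\mathbb P(E)$ restricts to zero on $D_1$ if and only if $\xi^rx=0$. This follows from hard Lefschetz in degrees at most $d-1$, and from weak Lefschetz in higher degrees. Hence $R'=R[\xi]/\mathrm{Ann}(\xi^r)$ satisfies Poincar\'e duality, and so it satisfies hard Lefschetz for $L$.

Thus $g^*\alpha=L\beta$ for some $\beta\in R'^{\,c-1}$. We have $L^2\beta=0$. Also $\beta\ne0$, because
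$$\int_{D_1}g^*\alpha\cdot\xi^{c-1}=(c-1)!\,a\int_Y\alpha^2\neq0.$$
The class $g_*\beta$ lies in $R$, and $Lg_*\beta=g_*g^*\alpha=L\alpha=0$. So $g_*\beta=\lambda\alpha$ with $\lambda\in\Q$.

For rational $\epsilon>0$ the class $L_\epsilon=L+\epsilon\xi$ is ample on $D_1$. The maps $L_\epsilon^2:R'^{\,c-1}\to R'^{\,c+1}$ are onto for $\epsilon\ge0$, so their kernels $P_\epsilon$ vary continuously. By induction the form $(-1)^{c-1}\int L_\epsilon x^2$ is non-negative on $P_\epsilon$ for $\epsilon>0$, hence also for $\epsilon=0$. It is non-degenerate on $P_0$ by hard Lefschetz, so it is positive definite there. Therefore
$$(-1)^{c-1}\lambda\int_Y\alpha^2=(-1)^{c-1}\int_{D_1}L\beta^2>0.$$
If $(-1)^c\int\alpha^2<0$, then $\lambda>0$. Lemma \ref{power}, applied to $\beta/\lambda$, gives $\alpha=0$, a contradiction.
\end{proof}

\section{The monodromy operator and the change of prime}

\begin{teo}\label{transfer}
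Suppose that the conclusion of Lemma \ref{tate}(ii) holds. Suppose also that, for one prime $v_0$, every numerically trivial morphism of $\M$ is killed by $H_{v_0}$. Then the weight-monodromy conjecture holds for all smooth proper varieties over finite extensions of $\Q_p$ and all primes $v$.
\end{teo}

By \cite{dJ}, and by \cite{Ts} when $v=p$, it is enough to treat a projective strictly semistable $X$. Let $n$ be its relative dimension. Let $Y^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of components of $X_k$. In $\M$ put
$$\mathbf E^a=\bigoplus_{\substack{0\le j\le m\\ 2j-m=a}}h(Y^{(m)})(j-m).$$
Let $\rho$ be the alternating sum of restrictions, from the summand $(m,j)$ to $(m+1,j+1)$. Let $\gamma$ be the adjoint sum of Gysin maps, from $(m,j)$ to $(m-1,j)$. Put $\partial=\rho+\gamma$. Let $N:\mathbf E^a\to\mathbf E^{a+2}(-1)$ be the identity from $(m,j)$ to $(m,j+1)$.

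Up to the signs of the summands, $(H_v(\mathbf E),\partial,N)$ is the first page of the weight spectral sequence; see \cite{RZ,Sa} for $v\ne p$ and \cite{Mok,Na1} for $v=p$. Since we work over $\Fp$, we get $[k:\Fp]$ copies of this page when $v\neq p$, and its underlying $\Q_p$-space when $v=p$. In particular $\partial^2=0$ in $\M$. The spectral sequence degenerates at the second page. The conjecture says that $N^r$ is an isomorphism from column $-r$ to column $r$ of that page.

\begin{lemma}\label{num}
In $\overline{\M}$, the map $N^r:H^{-r}(\mathbf E)\to H^r(\mathbf E)(-r)$ is an isomorphism for every $r\ge0$.
\end{lemma}
\begin{proof}
We follow \cite[4.2]{MS} and \cite[\S4]{GN}. Write $\mathrm{Num}^c$ for cycles of codimension $c$ modulo numerical equivalence, with real coefficients. Since $\overline{\M}$ is semisimple, it suffices to treat the complex
$$B=\bigoplus_{0\le j\le m}\ \bigoplus_c\mathrm{Num}^c(Y^{(m)}\times Z)$$
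for every smooth projective connected $Z$. Let $L$ come from ample classes on $X$ and $Z$. Give the summand $(m,j,c)$ the bidegree $(2j-m,\ 2c-n-\dim Z+m)$. Then $N$, $L$, $\partial$ commute and have bidegrees $(2,0)$, $(0,2)$, $(1,1)$. By hypothesis, $N$ and $L$ define an action of $SL_2\times SL_2$.

For $x$ in the summand $(m,j,c)$ and $y$ in the summand $(m,m-j)$, put $\psi(x,y)=(-1)^{c+j}\deg(xy)$. All other pairs of summands are orthogonal. Then $N$, $L$ and $\partial$ are skew for $\psi$. Let $w$ be the Weyl element of $SL_2\times SL_2$. The form $\psi(x,wy)$ is non-degenerate. The primitive projectors are algebraic, so Theorem \ref{index} shows that it is positive definite. The adjoint of $\partial$ is $\partial^*=-w^{-1}\partial w$.

Let $V_i$ be the irreducible $SL_2$-module of highest weight $i$. The conjugates of $\partial$ span a quotient of $V_1\boxtimes V_1$. The anticommutator therefore gives an equivariant map
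$$\mathrm{Sym}^2(V_1\boxtimes V_1)=(V_2\boxtimes V_2)\oplus\mathbb R\longrightarrow\End(B).$$
It kills the first summand, because $\partial^2=0$. So $\partial\partial^*+\partial^*\partial$ commutes with $SL_2\times SL_2$. Its kernel is the cohomology of $B$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Write each $\mathbf E^a$ as a sum of simple motives, and cancel the invertible components of $\partial$ one at a time. This splits $\mathbf E$ into a contractible complex and a complex $\mathbf M$ with numerically trivial differential. By Lemma \ref{num}, the maps $\mathbf M^{-r}\to\mathbf M^r(-r)$ induced by $N^r$ are invertible in $\overline{\M}$, hence in $\M$.

It remains to show that the differential $\partial_v$ of $H_v(\mathbf M)$ is zero. The degeneration gives
$$\mathrm{rank}(\mathbf M)-2\,\mathrm{rank}(\partial_v)=[k:\Fp]\sum_i b_i(X_K).$$
The right side does not depend on $v$, since $K$ has characteristic zero. For $v=p$ this uses the Hyodo--Kato isomorphism. By hypothesis $\partial_{v_0}=0$. Hence $\partial_v=0$ for all $v$.
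\end{proof}

\section{Unipotent motives}

In this section we assume $(T_\ell)$. We call a motive \emph{unipotent} if all eigenvalues of $F$ on it are $1$. Every motive has a largest unipotent summand, cut out by a polynomial in $F$.

Let $J_n$ be $\Q_\ell^n$ with $F$ acting by one unipotent block. The trace pairing on $\Hom_F(J_n,J_{n'})$ has rank one if $n=n'$, and is zero otherwise. Tensor products of the $J_n$ decompose like those of the irreducible representations of $SL_2$.

\begin{lemma}\label{type}
Let $S$ be simple and unipotent. Then $H_\ell(S)\cong J_n^m$ for some $n$ and $m$, and $\overline{\End}(S)$ is a central division algebra of degree $m$ over $\Q$. The integer $n$, which we call the type of $S$, determines $S$.
\end{lemma}
\begin{proof}
Write $H_\ell(S)=\bigoplus J_n^{m_n}$, omitting zero terms, and put $\mathcal D=\overline{\End}(S)$. By Lemma \ref{tate}, $\mathcal D\otimes\Q_\ell=\prod M_{m_n}(\Q_\ell)$. Since $\mathcal D$ is a division algebra, the $m_n$ are all equal.

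Lift a generator of the center of $\mathcal D$ to $\End(S)$. Its eigenvalues on $H_\ell(S)$ are the roots of one irreducible rational polynomial, with multiplicities $nm_n$. Its characteristic polynomial is rational, so these multiplicities are equal. Hence only one $n$ occurs. Two simple motives of the same type have a non-zero $\overline{\Hom}$ by Lemma \ref{tate}, so they are isomorphic.
\end{proof}

\begin{prop}\label{A}
Suppose that $F$ is not semisimple on some $H_\ell(Y)$. Then there is a unique motive $A$ with $H_\ell(A)\cong J_3$. It has a non-degenerate symmetric form $q:A\otimes A\to\mathbf 1$. Over any finite extension of $\Fp$, every such form is isometric to a rational multiple of $q$.
\end{prop}
\begin{proof}
The unipotent part of $h(Y)\otimes h(Y)^\vee$ has a realization with a summand $J_n\otimes J_n$, for some $n\ge2$, and hence a summand $J_3$. So there is a simple motive $A$ of type $3$. Let $\mathcal D=\overline{\End}(A)$ have degree $m$.

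Since $J_3\otimes J_3=J_1\oplus J_3\oplus J_5$, the space $\overline{\Hom}(A,A\otimes A)$ has dimension $m^3$. It is a module over $\mathcal D\otimes\mathcal D\otimes\mathcal D^{\rm op}$, which is central simple of degree $m^3$. This algebra is therefore split. Its Brauer class is that of $\mathcal D$, so $m=1$.

As $\mathrm{Sym}^2J_3=J_1\oplus J_5$, there is a numerically non-trivial symmetric form $q$ on $A$. It is non-degenerate because $A$ is simple.

Any other such form, over a finite extension, is $q(u\,\cdot,\cdot)$ with $u$ self-adjoint. Now $H_\ell(u)$ commutes with a power of $F$, which is a single block, so it has only one eigenvalue. Thus $u$ is a non-zero rational multiple of a unipotent element. The latter has a self-adjoint square root, given by the binomial series. This square root is the required isometry.
\end{proof}

\begin{prop}\label{aniso}
If $H_v(A)$ is anisotropic, then $H_v$ kills every numerically trivial morphism of $\M$.
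\end{prop}
\begin{proof}
By duality it is enough to treat a numerically trivial $z:\mathbf 1\to M$. Since $z$ commutes with $F$, we may take $M$ simple and unipotent. It suffices to show that $H_v(z\otimes z)=0$. The simple summands of $M\otimes M$ have odd type. By Lemma \ref{type}, the simple motive of type $2j+1$ is a summand of $A^{\otimes j}$. So we are reduced to a numerically trivial $z:\mathbf 1\to A^{\otimes j}$.

Put $V=H_v(A)$. By the first fundamental theorem of invariant theory, the $O(V)$-invariant forms of degree $e$ on $V^{\otimes j}$ are spanned by the complete contractions of $x^{\otimes e}$ with $q$. For $e>0$, the value of such a contraction at $H_v(z)$ is a numerically trivial endomorphism of $\mathbf 1$, so it is zero.

Hence $0$ lies in the closure of the orbit of $H_v(z)$ under $O(V)$, and so under $SO(V)$. If $H_v(z)\neq0$, then Kempf's rational form of the Hilbert--Mumford criterion \cite[Corollary 4.3]{Ke} gives a non-trivial cocharacter of $SO(V)$ over $\Q_v$. This is impossible, since $V$ is anisotropic.
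\end{proof}

\section{The reciprocity law}

\begin{defi}\label{lift}
A motive $M$ over $\Fp$ lifts to characteristic zero if there are a finite extension $K$ of $\Q_p$, a smooth projective $\mathcal V$-scheme $\mathcal Y$, an integer $j$, and an algebraic correspondence $e$ on $\mathcal Y_K$ which is idempotent in cohomology, such that the specialization of $(\mathcal Y_K,e,j)$ is isomorphic to $M$ in $\M(k)$.
\end{defi}

For a ternary quadratic space $V$ over a completion of $\Q$, let $\varepsilon(V)\in\mathbb Z/2$ be $0$ if $V$ is isotropic and $1$ otherwise. This is the invariant of the even Clifford algebra, and it does not change when the form is scaled.

We use the following case of the description of the torsor between \'etale and crystalline cohomology \cite{Wi}. Let $V$ be a crystalline representation with values in the special orthogonal group $G$ of a ternary form over $\Q_p$, with Hodge--Tate weights $m,0,-m$. Then the Kottwitz invariant of its $G$-isocrystal, in $\pi_1(G)=\mathbb Z/2$, is the class $m$ of the Hodge cocharacter. Suppose that all slopes are zero, and let $V'$ be the quadratic $\Q_p$-space of Frobenius invariants of the isocrystal over $\overline{\mathbb F}_p$. Then this says
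\begin{equation}\label{padic}
\varepsilon(V')=\varepsilon(V)+m.
\end{equation}

\begin{prop}\label{recip}
Assume $(T_\ell)$. If $A$ exists and lifts to characteristic zero, then $H_v(A)$ is anisotropic for some prime $v$.
\end{prop}
\begin{proof}
Let $(\mathcal Y_K,e,j)$ be a lift, and embed $K$ in $\mathbb C$. Its Betti realization $V$ is a rational Hodge structure of rank three and weight zero. Its types are $(m,-m)$, $(0,0)$, $(-m,m)$ for some $m\ge0$.

A relatively ample class on $\mathcal Y$ gives the usual polarization $Q$ of $V$. It has sign $(-1)^m$ on the real plane belonging to the two outer types, and it is positive on the orthogonal line. Hence
$$\varepsilon(V\otimes\mathbb R)=m+1.$$

The form $Q$ is built from cup products and the Lefschetz decomposition, so it is compatible with the comparison isomorphisms. By Lemma \ref{tate}(ii), the corresponding form on the special fiber is algebraic. By Proposition \ref{A} it is similar to $q$. Therefore
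$$\varepsilon(H_v(A))=\varepsilon(V\otimes\Q_v)\qquad(v\ne p).$$

At $p$, enlarge $K$ so that the Galois action has determinant one. The isocrystal of $V\otimes\Q_p$ over $\overline{\mathbb F}_p$ is $H_p(A)\otimes\breve{\Q}_p$, with Frobenius $F\otimes\sigma$. Choose $t\in\breve{\Q}_p$ with $t-\sigma(t)=1$. Then $\exp(t\log F)$ maps $H_p(A)$ isometrically onto the Frobenius invariants. By (\ref{padic}),
$$\varepsilon(H_p(A))=\varepsilon(V\otimes\Q_p)+m.$$

Hilbert reciprocity for $V$ now gives
$$\sum_{v<\infty}\varepsilon(H_v(A))=(m+1)+m=1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (a), $F$ is semisimple in $\ell$-adic cohomology, by Proposition \ref{A}. The trace pairing in Lemma \ref{tate}(i) is then perfect, so $H_\ell$ kills numerically trivial morphisms. In case (b) the same holds for $H_v$, by Proposition \ref{aniso}. Case (c) implies (b), by Proposition \ref{recip}. So Theorem \ref{transfer} applies in every case. The exactness of (\ref{IC}) follows from \cite{Ch}.
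\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
If $F$ is semisimple, then every unipotent motive is a sum of copies of $\mathbf 1$, by Lemma \ref{type}. Such a motive lifts.

Conversely, assume the lifting property, and suppose that $F$ is not semisimple on some $H_\ell(Y)$. Then $A$ exists and lifts, so $H_v(A)$ is anisotropic for some $v$. An anisotropic orthogonal group has no non-trivial unipotent element, so $F$ acts trivially on $H_v(A)$. By $(T_v)$ and Lemma \ref{tate}, $\overline{\End}(A)$ has dimension $9$. But $\overline{\End}(A)=\Q$, a contradiction.

So $F$ is semisimple for all $v$. Lemma \ref{tate} now gives the Lefschetz standard conjecture and the equality of homological and numerical equivalence. The form in Theorem \ref{index} is then non-degenerate on primitive algebraic classes. Hence it is positive definite, which is the Hodge standard conjecture.
\end{proof}

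\appendix
\section{An example for a Tate curve}

We show that $A$ would produce the kind of non-exactness found in \cite{CCDI}. Let $X$ be a Tate curve over $\mathbb Z_p$ whose special fiber is a polygon with $n\ge3$ sides. Let $M$ be a motive and $g$ an automorphism of $M$. Take the constant $F$-isocrystal $V=H_p(M)$ on each side. Glue by $g$ at one node and by the identity at the others, and call the result $E$.

The Mayer--Vietoris sequence gives $H^1_{\rm rig}(X_k,E)=V/(g-1)V$. Residues identify the quotient of $H^1_{\rm dR}(X_K,E)$ by this subspace with $V^g$. By the residue description of the monodromy \cite[\S3]{CCDI}, $N$ induces $n$ times the natural map
$$V^g\longrightarrow V/(g-1)V.$$
So the invariant cycles sequence for $E$ is exact if and only if all Jordan blocks of $g$ with eigenvalue $1$ have size one.

Assume $(T_p)$, and suppose that $A$ exists for $\ell=p$. Take $M=A$ and $g=F$. Then $E$ is unipotent and is glued by an algebraic isometry. The map above is zero, and the image of rigid cohomology has codimension one in $\ker N$.

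\end{document}
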